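\documentclass[letterpaper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Heat flow into the cusps and the optimality of Ford spheres}
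\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider families of non-overlapping balls of diameter at most one which rest on a plane. We prove that, for every $s>2$, the sum per unit area of the $s$-th powers of the diameters is largest for the Ford spheres of the Eisenstein integers, and that no other periodic packing attains this value. In particular, such balls fill at most $0.7312\ldots$ of the slab of height one, and this is sharp. The result comes from a comparison theorem for arbitrary horoball packings of hyperbolic $3$-space, which bounds the probability that Brownian motion lies in the packing at any given time. We also obtain sharp bounds for the Eisenstein series of all cusped hyperbolic $3$-manifolds. The proofs combine a maximum principle for Killing fields with a folding of hyperbolic space onto a Coxeter tetrahedron.
\end{abstract}

\maketitle

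\section{Introduction}

The subject of this paper is an extremal property of Ford spheres, together with the comparison theorem for heat flow that lies behind it. We treat two questions. The first is Euclidean: how much volume can be packed into balls of bounded size if all of them have to touch a given plane? The second is hyperbolic: which arrangement of cusps captures Brownian motion most efficiently? The same configuration answers both (see section \ref{s:main}).

\begin{definition}
A \emph{packing over the plane} is a family $\cB$ of closed Euclidean balls in $\CC\times[0,\infty)$, with disjoint interiors, such that every $B\in\cB$ has diameter $d_B\le 1$ and touches $\CC\times\{0\}$ at a point $z_B$. Its \emph{$s$-density} is
\[
\delta_s(\cB)=\limsup_{R\to\infty}\frac{1}{\pi R^2}\sum_{|z_B|\le R}d_B^{\,s}.
\]
\end{definition}

The number $\frac{\pi}{6}\delta_3(\cB)$ is the upper proportion of the slab $\CC\times[0,1]$ filled by the balls. The classical examples come from Diophantine approximation \cite{fo,no}. Let $K=\mathbb{Q}(\sqrt{-3})$ and let $\cO$ be its ring of integers. The \emph{Eisenstein Ford spheres} are the balls of diameter $|c|^{-2}$ resting at the points $a/c$, where $a,c\in\cO$ are coprime and $c\neq0$. The lattice $\cO$ has covolume $\sqrt3/2$. Counting the reduced fractions with a given denominator, we find that for $s>2$ their $s$-density is
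\begin{equation}\label{eq:const}
\delta_s^*=\frac{2}{\sqrt3}\,\frac{\zeta_K(s-1)}{\zeta_K(s)},
\end{equation}
where $\zeta_K$ is the Dedekind zeta function. For $s\le2$ it is infinite.

Propp and Kenyon asked whether Ford's construction maximises area among discs tangent to a line. We are concerned with the corresponding problem in space, for volume and for all other exponents. Its two limiting cases are well known theorems. When $s\to\infty$ only the balls of diameter one count, and the problem is solved by Thue's theorem on the hexagonal packing of discs (see \cite{ft}). When $s\to2$ the relevant quantity is the density of the balls regarded as horoballs in hyperbolic space. B\"or\"oczky \cite[Theorem 4]{bo}, extending the simplex bound of Rogers \cite{ro}, proved that this density is at most $0.8532\ldots$, and Meyerhoff \cite{me} applied the bound to cusps of hyperbolic $3$-manifolds. These results estimate one Voronoi cell at a time. By contrast, $\delta_s$ depends on the hyperbolic distances from one horoball to all the others. We know of no $s\in(2,\infty)$ for which its maximum had been determined. Our first result gives it for all of them.

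\begin{theorem}\label{thm:ford}
Let $s>2$. Every packing over the plane satisfies
\[
\delta_s(\cB)\le\frac{2}{\sqrt3}\,\frac{\zeta_K(s-1)}{\zeta_K(s)}.
\]
If $\cB$ is invariant under a lattice of translations, then equality holds if and only if $\cB$ is congruent to the family of Eisenstein Ford spheres. In particular, the largest proportion of the slab that can be filled is
\[
\frac{\pi}{3\sqrt3}\,\frac{\zeta_K(2)}{\zeta_K(3)}=0.7312\ldots
\]
\end{theorem}

Note that we maximise a sum under a separation constraint. Universal optimality in the sense of Cohn and Kumar \cite{ck}, recently established for the triangular lattice in \cite{oa}, concerns minimisation at fixed density and bounds such sums from the other side.

Theorem \ref{thm:ford} is the average of an inequality that holds at every point. Let $\HH=\{(z,y):z\in\CC,\ y>0\}$ be hyperbolic $3$-space. For a horoball $B$ we denote by $h_B$ the exponential of the signed distance to $\partial B$, counted positively inside $B$. A \emph{horoball packing} is a non-empty family $\cP$ of horoballs with disjoint interiors. No symmetry is assumed. Its \emph{height function} and its \emph{Eisenstein series} are
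\[
H_\cP(x)=\sup_{B\in\cP}h_B(x),\qquad E_\cP(x,s)=\sum_{B\in\cP}h_B(x)^s .
\]
If $\cP$ is the lift of disjoint cusp neighbourhoods of a manifold, then $E_\cP$ is the sum of the usual Eisenstein series of the cusps. The \emph{Ford packing} $\cF$ consists of the Eisenstein Ford spheres and the horoball $B_\infty=\{y\ge1\}$. Given $\cP$ and $x\in\HH$, we put
\[
x^*=\big(0,\max\{1,H_\cP(x)\}\big)\in\HH .
\]

\begin{theorem}\label{thm:eis}
Let $\cP$ be a horoball packing, $x\in\HH$ and $s>2$. Then
\[
E_\cP(x,s)\le E_\cF(x^*,s),
\]
and equality implies that $\cP$ is isometric to $\cF$. In particular, if $x$ is not interior to any horoball of $\cP$, then
\[
E_\cP(x,s)\le 2\,(1-3^{1-s})\,\frac{\zeta(s)\zeta(s-1)}{\zeta_K(s)} .
\]
\end{theorem}

The density of a general packing of hyperbolic space is a delicate notion. It is usually defined cell by cell, or for invariant random packings (see \cite{br,bmp}). Averaging against the heat kernel makes sense for every packing, at every point and at every scale. We show that these averages obey a sharp bound as well. Denote by $(W_t)$ Brownian motion in $\HH$ and by $\mathbb{P}_x$ its law when $W_0=x$.

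\begin{theorem}\label{thm:heat}
Let $\cP$ be a horoball packing and $x\in\HH$. For every $t>0$ and every $\theta>0$,
\[
\mathbb{P}_x\big(H_\cP(W_t)>\theta\big)\le\mathbb{P}_{x^*}\big(H_\cF(W_t)>\theta\big).
\]
\end{theorem}

The packing $\cF$ is the lift of the maximal cusp of the figure-eight knot complement. So, at each time and for a given starting depth, no hyperbolic $3$-manifold sends more Brownian mass into its cusps than this one. The B\"or\"oczky--Meyerhoff bound is the limit $t\to\infty$ (see Example \ref{ex:limits}).

The three theorems are proved by transplanting solutions of the heat equation from $\cF$ to $\cP$, where they become supersolutions. For radial solutions this is the method of Cheeger and Yau \cite{cy}. Our model solutions depend on all three variables, and two things are needed to handle them. In section \ref{s:mono} we show that their gradients stay in an explicit cone. This is in the spirit of Hamilton's maximum principle \cite{ha} and of the monotonicity results of Atar and Burdzy \cite{ab}. In section \ref{s:fold} we construct a map from $\HH$ to a fundamental domain of $\cF$ which is adapted to that cone. Its first step cuts a union of enlarged horoballs into pieces, as Edelsbrunner \cite{ed} does for Euclidean balls. The comparison of Laplacians is carried out in section \ref{s:lap}.

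\section{Preliminaries on horoballs and the heat semigroup}\label{s:pre}

In this section we fix the notation and collect the standard facts that will be used.

\subsection{Horoballs}
In the half-space model $h_{B_\infty}=y$, and a ball $B$ resting on the plane has
\begin{equation}\label{eq:hB}
h_B(z,y)=\frac{d_B\,y}{|z-z_B|^2+y^2}.
\end{equation}
Thus $|\nabla h_B|=h_B$ and $\Delta h_B^s=s(s-2)h_B^s$, where $\Delta=\operatorname{div}\nabla$. Moreover $h_Bh_{B'}\le1$ whenever $B$ and $B'$ have disjoint interiors.

We also identify $\HH$ with the future sheet of $\langle x,x\rangle=1$ in Minkowski space of signature $(1,3)$. The Riemannian product of tangent vectors is $\xi\cdot\xi'=-\langle\xi,\xi'\rangle$. A \emph{linear function} on $\HH$ is the restriction $b$ of a linear form. Its Hessian $\nabla^2b$ is $b$ times the metric. For $V\in\HH$ the Klein chart centred at $V$ is
\[
[V,\kappa]=\frac{V+\kappa}{\sqrt{1-|\kappa|^2}},\qquad \kappa\in T_V\HH,\quad|\kappa|<1 .
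\]
Each horoball has a future null vector $v_B$ such that $h_B(x)=1/\langle x,v_B\rangle$. Two horoballs have disjoint interiors if and only if $\langle v_B,v_{B'}\rangle\ge2$, with equality when they are tangent. Throughout the paper
\[
A=\sqrt{3/2},\qquad \cE(\cP)=\{x\in\HH:H_\cP(x)\le1/A\}.
\]

\begin{lemma}\label{lem:four}
If four horoballs of a packing satisfy $h_B(x)\ge1/A$ at some point $x$, then they are mutually tangent and all four inequalities are equalities.
\end{lemma}

\begin{proof}
The sum $w$ of their null vectors satisfies $\langle w,w\rangle\ge24$. By the reverse Cauchy--Schwarz inequality, $4A\ge\langle x,w\rangle\ge\langle w,w\rangle^{1/2}\ge\sqrt{24}=4A$.
\end{proof}

\subsection{The Ford packing}\label{ss:ford}
The following description is classical (see \cite{egm}). Consider the linear functions
\[
b_1=\frac{|z|^2+y^2-1}{2y},\quad b_2=\frac{\frac12-\re z}{y},\quad b_3=\frac{\re z-\sqrt3\im z}{2y},\quad b_4=\frac{\im z}{y},
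\]
and the tetrahedron $D=\{b_1,b_2,b_3,b_4\ge0\}$. Along the wall $\Pi_k=\{b_k=0\}$ the vector $\nu_k=\nabla b_k$ is a unit normal. The pairs of consecutive walls meet at angles $\pi/3$, $\pi/3$, $\pi/6$, and the other pairs are orthogonal. The reflections $r_k$ in the walls generate a Coxeter group $\Gamma$ with fundamental domain $D$, which contains $\mathrm{PGL}_2(\cO)$ with index two. We have
\begin{equation}\label{eq:refl}
b_k\circ r_k=-b_k,\qquad b_i\circ r_k=b_i+2c_{ik}b_k\quad(i\ne k),
\end{equation}
where $c_{ik}\ge0$, and $c_{ik}=0$ unless $|i-k|=1$. The packing $\cF$ is the $\Gamma$-orbit of $B_\infty$, and $H_\cF=y\ge1/A$ on $D$.

The walls $\Pi_1,\Pi_2,\Pi_3$ meet at the point $o=(\frac12+\frac{i}{2\sqrt3},\frac1A)$. The $24$ copies of $D$ around $o$ form a regular ideal tetrahedron, and the horoballs of $\cF$ at its vertices are mutually tangent. The other vertices of $D$ are the vertex $\infty$ of this tetrahedron, the midpoint $(0,1)$ of an edge, and the centre of a face. Let $e_1,e_2,e_3$ be the unit vectors at $o$ pointing to them, in this order. Then
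\[
e_1\cdot e_2=e_2\cdot e_3=1/\sqrt3,\qquad e_1\cdot e_3=1/3,
\]
and $D$ is the set of points $[o,c_1e_1+c_2e_2+c_3e_3]$ of $\HH$ such that
\begin{equation}\label{eq:D}
c_1,c_2,c_3\ge0,\qquad c_1+\sqrt3\,c_2+3c_3\le1 .
\end{equation}

The equality cases of our theorems rest on the following characterisation.

\begin{lemma}\label{lem:rigid}
If $\cE(\cP)$ has zero volume, then $\cP$ is isometric to $\cF$.
\end{lemma}

\begin{proof}
Since $H_\cP$ is continuous, $H_\cP\ge1/A$ everywhere. Move any given horoball of $\cP$ to $B_\infty$. By \eqref{eq:hB}, the set where $H_\cP=y$ is
\[
\Big\{(z,y):y^2\ge\sup_{B\ne B_\infty}\big(d_B-|z-z_B|^2\big)\Big\}.
\]
Hence the supremum is at least $2/3$ for every $z$. Only balls with $d_B\ge2/3$ can realise it, and the balls of diameter at least $1/2$ form a locally finite family. So the plane is tiled by bounded convex polygons, on each of which one ball realises the supremum. Apply Lemma \ref{lem:four} above a vertex of the tiling. It shows that exactly three polygons meet there, and that their balls have diameter one and are mutually tangent. The polygons are therefore regular hexagons, and the balls tangent to $B_\infty$ form a hexagonal layer.

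It follows that, with any three mutually tangent horoballs, $\cP$ contains both horoballs tangent to all three. Passing from one regular ideal tetrahedron to its neighbours, we see that $\cP$ contains a copy of $\cF$. A further horoball $B$ would satisfy $h_B\le1/H_\cF\le A$ everywhere, which is impossible.
\end{proof}

\subsection{The heat semigroup}\label{ss:heat}
Let $P_t=e^{t\Delta}$. We normalise Brownian motion so that $P_t$ is its transition semigroup. The kernel of $P_t$ at distance $\rho$ is
\[
(4\pi t)^{-3/2}\frac{\rho}{\sinh\rho}\,e^{-t-\rho^2/4t}.
\]
We write $C^\infty_b$ for the space of smooth functions that are bounded together with each of their covariant derivatives. If $G\in C_b^\infty$, then $P_tG$ is bounded in $C_b^\infty$ uniformly in $t\ge0$.

For $s>2$ we put $\mu=s(s-2)$ and $R_\mu=\int_0^\infty e^{-\mu t}P_t\,dt$. Let $u$ be bounded and Lipschitz, and let $g$ be bounded. Testing against the heat kernel gives
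\begin{equation}\label{eq:test}
\Delta u\le g\ \text{ in distributions}\quad\Longrightarrow\quad\Delta P_tu\le P_tg\ \text{ for }t>0 .
\end{equation}
Integrating the derivative of $e^{-\mu t}P_tu$, we deduce
\begin{equation}\label{eq:res}
(\mu-\Delta)u\ge g\ \text{ in distributions}\quad\Longrightarrow\quad u\ge R_\mu g .
\end{equation}

Eisenstein series can be expressed through $R_\mu$. For $L>1$, fix a smooth non-decreasing function $\chi_L$ which vanishes on $[0,L]$ and equals one near infinity. The function $R_\mu(\chi_L\circ h_{B_\infty})$ is positive, bounded and depends only on $y$. For $y<L$ it solves $\Delta u=\mu u$, so it equals $c\,y^s$ there, with $c>0$. For any packing we have $\chi_L\circ H_\cP=\sum_B\chi_L\circ h_B$. Therefore
\begin{equation}\label{eq:eisres}
R_\mu(\chi_L\circ H_\cP)=c\,E_\cP(\cdot,s)\quad\text{on }\{H_\cP\le L\},
\end{equation}
where $c$ does not depend on $\cP$. In particular the series $E_\cP(\cdot,s)$ converges, and it is a smooth solution of $\Delta u=\mu u$.

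\subsection{Gluing supersolutions}
We will verify differential inequalities piece by piece, by means of the next lemma.

\begin{lemma}\label{lem:glue}
Let $Z'\subset Z\subset\HH$ be closed semialgebraic sets with $\dim Z'\le1$, such that $Z\setminus Z'$ is a smooth surface. Let $u$ be continuous on $\HH$ and let $g$ be bounded. Suppose that
\begin{enumerate}
\item off $Z$ the function $u$ is smooth, $\nabla u$ is bounded and $\Delta u\le g$;
\item near each point of $Z\setminus Z'$ the field $\nabla u$ extends continuously to $Z$ from either side, and the two derivatives of $u$ in the normal directions leaving $Z$ have non-positive sum.
\end{enumerate}
Then $u$ is Lipschitz and $\Delta u\le g$ in distributions.
\end{lemma}

\begin{proof}
A dense set of geodesic segments meet $Z$ in finitely many points, so $u$ is Lipschitz. For a test function $\eta\ge0$ supported off $Z'$, Green's formula on both sides of $Z$ gives $-\int\nabla u\cdot\nabla\eta\le\int g\eta$. For a general $\eta\ge0$, multiply it by a cut-off which vanishes near $Z'$ and equals one outside the $\varepsilon$-neighbourhood of $Z'$. The gradient of the cut-off has local $L^1$ norm $O(\varepsilon)$, and we let $\varepsilon\to0$.
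\end{proof}

\section{Monotone functions and heat flow}\label{s:mono}

This section deals only with the Ford packing. We isolate a property of $\Gamma$-invariant functions which is preserved by heat flow, and which is all that we will need to know about the model solutions. For $1\le i,j\le4$ consider the Killing field
\[
X_{ij}=b_j\nabla b_i-b_i\nabla b_j .
\]

\begin{definition}
A smooth $\Gamma$-invariant function $F:\HH\to\R$ is \emph{monotone} if $X_{ij}F\ge0$ on $D$ whenever $i<j$.
\end{definition}

Since $X_{ij}=b_j^2\nabla(b_i/b_j)$, this says that the ratios $b_i/b_j$, for $i<j$, do not decrease along the gradient of $F$. Note that, by invariance, $\nabla F$ is tangent to every wall.

\begin{lemma}\label{lem:mono}
Let $F$ be monotone.
\begin{enumerate}
\item If $k<j$, then $\nabla b_j\cdot\nabla F\le b_j\,\nabla^2F(\nu_k,\nu_k)$ on $D\cap\Pi_k$.
\item If $\phi=b_4-a_1b_1-a_2b_2-a_3b_3$ with all $a_k\ge0$, then $b_4\,\nabla\phi\cdot\nabla F\le\phi\,\nabla b_4\cdot\nabla F$ on $D$.
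\item If $(z,y)\in D$ and $y'\ge\max\{1,y\}$, then $F(z,y)\le F(0,y')$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $X_{kj}F$ vanishes on $\Pi_k$ and is non-negative on $D$. Hence its derivative along $\nu_k$ is non-negative in the interior of the face $D\cap\Pi_k$, and by continuity on the whole face. On $\Pi_k$ we have $b_k=0$, $\nabla^2b_k=0$ and $\nu_k\cdot\nabla F=0$. So this derivative equals $b_j\nabla^2F(\nu_k,\nu_k)-\nabla b_j\cdot\nabla F$, which gives (1).

Claim (2) follows from $b_4\nabla\phi-\phi\nabla b_4=-\sum_ka_kX_{k4}$.

For (3) observe that $1/y=2b_2+4b_3+2\sqrt3\,b_4$. Therefore
\begin{gather*}
4X_{23}+2\sqrt3X_{24}=-\partial_{\re z},\qquad 2X_{24}+4X_{34}=-\partial_{\im z},\\
2X_{12}+4X_{13}+2\sqrt3X_{14}=\re z\,\partial_{\re z}+\im z\,\partial_{\im z}+y\,\partial_y .
\end{gather*}
Since $\re z,\im z\ge0$ on $D$, the function $F$ is there non-increasing in $\re z$ and $\im z$, and non-decreasing in $y$. Now move from $(z,y)$ vertically to $(z,y')$, and then horizontally to $(0,y')$.
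\end{proof}

\begin{proposition}\label{prop:preserve}
If $G\in C_b^\infty$ is monotone, then so is $F_t=P_tG$ for every $t\ge0$.
\end{proposition}

\begin{proof}
Let $\cC$ be the convex cone of Killing fields generated by the $X_{ij}$ with $i<j$. We first observe that each averaging operator $X\mapsto\frac12(X+(r_k)_*X)$ maps $\cC$ into itself. Indeed, by \eqref{eq:refl} it sends $X_{ij}$ to zero if $k\in\{i,j\}$, and to
\[
X_{ij}+c_{ik}X_{kj}+c_{jk}X_{ik}
\]
otherwise. In the latter case, $c_{ik}\neq0$ forces $k=i\pm1$ and hence $k<j$. In the same way $c_{jk}\ne0$ forces $i<k$.

We now introduce a weight. For a Killing field $X$ put $\|X\|_x^2=|X(x)|^2+|\nabla X(x)|^2$. For each $x$ this is a Euclidean norm on the space of Killing fields, and the family of norms is equivariant under isometries. By homogeneity and compactness of the unit sphere, the first two derivatives of $x\mapsto\|X\|_x$ are bounded by a universal multiple of $\|X\|_x$. The function $\Psi=E_\cF(\cdot,3)$ is $\Gamma$-invariant, is at least $y^3$, and satisfies $|\nabla\Psi|\le3\Psi$ and $\Delta\Psi=3\Psi$. Hence there is a constant $C$ such that $w_X(x)=\Psi(x)\|X\|_x$ satisfies
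\[
\Delta w_X<Cw_X\qquad\text{for every }X\ne0 .
\]

Fix $T>0$ and suppose that the quotient
\[
e^{-Ct}\,\frac{XF_t(x)}{w_X(x)},\qquad x\in D,\quad 0\le t\le T,\quad X\in\cC\setminus\{0\},
\]
takes a negative value. It is unchanged by rescaling $X$, and it tends to zero uniformly as $y\to\infty$. So it attains a minimum $-m<0$ at some $(x_0,t_0,X)$, and $t_0>0$ because $G$ is monotone.

Suppose $r_k$ fixes $x_0$. Averaging $X$ over $r_k$ does not change $XF_{t_0}(x_0)$, and it strictly decreases $\|X\|_{x_0}$ unless $X$ is $r_k$-invariant. By minimality $X$ is $r_k$-invariant. These reflections generate the stabiliser $\Gamma_0$ of $x_0$, and $\Gamma_0D$ is a neighbourhood of $x_0$. The function
\[
U(x,t)=XF_t(x)+m\,e^{Ct}w_X(x)
\]
is $\Gamma_0$-invariant. It is therefore non-negative on a full neighbourhood of $x_0$ for $t\le t_0$, and it vanishes at $(x_0,t_0)$. This implies $(\partial_t-\Delta)U\le0$ at $(x_0,t_0)$. On the other hand $XF_t$ solves the heat equation, since $X$ is a Killing field. Thus $(\partial_t-\Delta)U=m\,e^{Ct}(Cw_X-\Delta w_X)>0$, a contradiction.
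\end{proof}

\begin{corollary}\label{cor:mono}
For $s>2$ and $L>1$, the functions $R_\mu(\chi_L\circ H_\cF)\in C_b^\infty$ and $E_\cF(\cdot,s)$ are monotone.
\end{corollary}

\begin{proof}
The function $\chi_L\circ H_\cF$ belongs to $C_b^\infty$ and equals $\chi_L(y)$ on $D$. In the interior of $D$, the ratio $b_i/b_j$ with $i<j$ is increasing in $y$ if $i=1$ and independent of $y$ otherwise. So $\chi_L\circ H_\cF$ is monotone, and Proposition \ref{prop:preserve} gives the first claim. The second follows from \eqref{eq:eisres}, since $L$ is arbitrary.
\end{proof}

\section{Folding a packing onto the tetrahedron}\label{s:fold}

Here we associate a map $\Theta:\HH\to D$ with a packing. The construction is purely geometric, and it suffices to carry it out for finite packings in general position.

\subsection{Generic packings}\label{ss:generic}
We say that $B\in\cP$ is \emph{active} at $V\in\cE(\cP)$ if $h_B(V)=1/A$. In that case
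\[
v_B=A(V+n),
\]
where $n$ is the unit vector at $V$ pointing to the centre of $B$. Let $\cS_1(V)$ be the set of these vectors $n$.

\begin{definition}
A horoball packing is \emph{generic} if it is finite, no two of its horoballs are tangent, and $\cS_1(V)$ is linearly independent for every $V\in\cE(\cP)$.
\end{definition}

\begin{lemma}\label{lem:approx}
For every horoball packing $\cP$ there are generic packings $\cP_N$ such that $H_{\cP_N}$ increases to $H_\cP$ and $E_{\cP_N}$ increases to $E_\cP$.
\end{lemma}

\begin{proof}
Enumerate the horoballs, keep the first $N$, and multiply their null vectors by $1+\varepsilon_N$, where $\varepsilon_N>0$ decreases to zero. There are no tangencies, so by Lemma \ref{lem:four} at most three horoballs are active at a point. Their null vectors are linearly independent. If $\cS_1(V)$ is dependent, then $V$ lies in the span of these null vectors, and it is determined by the linear equations $\langle V,v_B\rangle=A$. For a given pair or triple, the solution satisfies $\langle V,V\rangle=1$ for at most one value of $\varepsilon_N$. We avoid these finitely many values.
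\end{proof}

In the rest of this section and in section \ref{s:lap}, the packing $\cP$ is generic and $\cE=\cE(\cP)$. This set is closed and non-empty. Since $\langle v_B,v_{B'}\rangle=A^2(1-n\cdot n')$ for active horoballs, distinct elements of $\cS_1(V)$ satisfy
\begin{equation}\label{eq:obtuse}
n\cdot n'<-1/3 .
\end{equation}

\subsection{Frames}\label{ss:frames}
Fix $V\in\cE$ and denote the elements of $\cS_1(V)$ by $n_i$. Their spherical convex hull is empty, a point, an arc or a triangle. An arc joining two of them is called a \emph{side}. We define two more sets of unit vectors.
\begin{itemize}
\item $\cS_2(V)$ is the set of points $m$ on a side such that $m\cdot n\le1/\sqrt3$ for both endpoints $n$ of that side.
\item $\cS_3(V)$ is empty unless the hull is a triangle. In that case it is the set of points $f$ of the triangle such that $f\cdot n\le1/3$ for all $n\in\cS_1(V)$ and $f\cdot m\le1/\sqrt3$ for all $m\in\cS_2(V)$.
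\end{itemize}
Let $\lambda$ be the linear form on the span of $\cS_1(V)$ given by $\lambda(\sum\beta_in_i)=\sum\beta_i$. A unit vector $f=\sum\beta_in_i$ satisfies $1=\sum\beta_i\,n_i\cdot f$. Hence
\begin{equation}\label{eq:lambda}
\lambda=1\text{ on }\cS_1(V),\qquad\lambda\ge\sqrt3\text{ on }\cS_2(V),\qquad\lambda\ge3\text{ on }\cS_3(V).
\end{equation}
If $m\in\cS_2(V)$ lies on the side opposite to a vertex $n$, then \eqref{eq:obtuse} and \eqref{eq:lambda} give
\begin{equation}\label{eq:opposite}
m\cdot n\le-\lambda(m)/3\le-1/\sqrt3 .
\end{equation}
Together with the definitions, this shows that for all $k,l\in\{1,2,3\}$
\begin{equation}\label{eq:gram}
f\cdot f'\le e_k\cdot e_l\qquad\text{if }f\in\cS_k(V),\ f'\in\cS_l(V).
\end{equation}

\begin{definition}
Let $I\subset\{1,2,3\}$. A \emph{frame of type $I$} at $V$ is a family $(f_k)_{k\in I}$ such that $f_k\in\cS_k(V)$ and $f_k\cdot f_l=e_k\cdot e_l$ for all $k,l\in I$.
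\end{definition}

\begin{proposition}\label{prop:frames}
Every non-negative combination $\kappa$ of the elements of $\cS_1(V)$ can be written in exactly one way as $\kappa=\sum_{k\in I}c_kf_k$, where $(f_k)_{k\in I}$ is a frame and all $c_k>0$.
\end{proposition}

\begin{proof}[Proof of uniqueness]
Given two such expressions, put $\sigma=\sum c_ke_k$ and $\sigma'=\sum c_k'e_k$. Then $|\sigma|=|\sigma'|=|\kappa|$, and by \eqref{eq:gram}
\[
|\kappa|^2=\sum c_kc'_l\,f_k\cdot f'_l\le\sigma\cdot\sigma'\le|\kappa|^2 .
\]
So $\sigma=\sigma'$, and the types and coefficients agree. Equality in the first inequality gives $f_k\cdot f_k'=1$ for $k\in I$.
\end{proof}

\begin{proof}[Proof of existence]
The vector $\kappa=0$ corresponds to the empty frame. A subfamily of a frame is a frame, so it is enough to cover the spherical hull of $\cS_1(V)$ by hulls of frames. We use spherical distances and put $\gamma=\arccos(1/\sqrt3)$, so that
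\[
\sin\gamma=\sqrt{2/3},\qquad\cos2\gamma=-1/3,\qquad\sin2\gamma=2\sqrt2/3 .
\]
The sides have length in $(2\gamma,\pi)$. A point of a side either belongs to $\cS_2(V)$, or lies between an endpoint $n$ and the point $m\in\cS_2(V)$ of that side at distance $\gamma$ from $n$. In the second case $(n,m)$ is a frame.

It remains to cover the interior of a triangle. By the cosine rule and \eqref{eq:obtuse}, each angle $\alpha$ of the triangle satisfies $\cos\alpha<(-\frac13-\frac19)/\frac89=-\frac12$. Thus $2\pi/3<\alpha<\pi$. We construct two families of frames.

\smallskip
(a) \emph{Let $f$ be at distance $\pi-2\gamma$ from $n_1$, in an inward direction making angles $\psi_2,\psi_3\ge\pi/3$ with the sides $n_1n_2$ and $n_1n_3$. Then $(n_1,f)$ is a frame of type $\{1,3\}$.}

We must check that $f\in\cS_3(V)$. The opposite side is at distance more than $\pi/2$ from $n_1$, so $f$ lies in the triangle. If $\ell$ is the length of $n_1n_j$, then
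\[
f\cdot n_j=\tfrac13\cos\ell+\tfrac{2\sqrt2}{3}\sin\ell\cos\psi_j\le-\tfrac19+\tfrac49=\tfrac13 .
\]
Since $\psi_j\in[\pi/3,2\pi/3]$, the distance from $f$ to the great circle $n_1n_j$ has sine $\sin2\gamma\sin\psi_j\ge\sin\gamma$. Finally, by \eqref{eq:opposite}, a point of $\cS_2(V)$ on the opposite side is at distance at least $\pi-\gamma$ from $n_1$, hence at least $\gamma$ from $f$.

\smallskip
(b) \emph{Let $m\in\cS_2(V)$ lie on $n_1n_2$, and let $\hat m$ be the point at distance $\gamma$ from $m$ along the inward perpendicular. Then $(m,\hat m)$ is a frame of type $\{2,3\}$.}

Let $\psi\in[\gamma,\pi-\gamma]$ be the distance from $m$ to $n_1$, and let $\alpha$ be the angle at $n_1$. The product of $\hat m$ with the inward unit normal of the side $n_1n_3$ is
\[
\cos\gamma\sin\psi\sin\alpha-\sin\gamma\cos\alpha\ \ge\ \sin\gamma\Big(\frac{\sin\alpha}{\sqrt3}-\cos\alpha\Big)\ \ge\ \sin\gamma .
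\]
The last step holds because the bracket is concave on $[2\pi/3,\pi]$ and equals one at both ends. The same applies to $n_2n_3$. So $\hat m$ lies in the triangle, at distance at least $\gamma$ from every side. For $j=1,2$ we have $\hat m\cdot n_j=(m\cdot n_j)/\sqrt3\le1/3$. By \eqref{eq:opposite}, the distance from $\hat m$ to $n_3$ is at least $\pi-2\gamma$. Hence $\hat m\in\cS_3(V)$.

Note that if $\psi=\gamma$, then $(n_1,m,\hat m)$ is a frame of type $\{1,2,3\}$. Its hull is a triangle with angle $\pi/2$ at $m$ and angle $\pi/3$ at $n_1$.

\smallskip
Now let $\xi$ be an interior point of the triangle, at distance $\tau$ from its boundary. Then $\tau$ is also the least distance from $\xi$ to the three great circles.

Suppose first that $\tau>\gamma$. If all vertices are at distance at least $\pi-2\gamma$ from $\xi$, then $\xi\in\cS_3(V)$. Otherwise some vertex is at distance $d<\pi-2\gamma$. The arc from this vertex to $\xi$ makes angles with the adjacent sides whose sines are at least $\sin\tau/\sin d>\sqrt3/2$. So $\xi$ is covered by (a).

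Suppose now that $\tau\le\gamma$, and let $m$ be a nearest boundary point, say on $n_1n_2$. If $m\in\cS_2(V)$, then $\xi$ is covered by (b). Otherwise we may assume that $m$ is at distance less than $\gamma$ from $n_1$. The right triangle $n_1m\xi$ has hypotenuse $d<\pi/2$ and an acute angle $\psi_2$ at $n_1$. If $\psi_2\le\pi/3$, then $\xi$ lies in the hull of the frame of type $\{1,2,3\}$ described above. If $\psi_2>\pi/3$, then $\sin d=\sin\tau/\sin\psi_2<\sin2\gamma$, so $d<\pi-2\gamma$. Moreover $\sin\psi_3\ge\sin\psi_2$ by the choice of $m$, so $\psi_3>\pi/3$. Hence $\xi$ is covered by (a).
\end{proof}

\begin{remark}\label{rem:all}
By uniqueness, the frames with at least two elements are exactly those constructed in the proof: the pairs $(n,m)$, the families {\rm(a)} and {\rm(b)}, and the triples $(n,m,\hat m)$.
\end{remark}

\subsection{The folding map}
We call a pair $(V,\kappa)$ \emph{admissible} if $V\in\cE$, $|\kappa|<1$, and $\kappa=\sum\beta_in_i$ is a non-negative combination of $\cS_1(V)$ with $\lambda(\kappa)\le1$. Writing $v_i=A(V+n_i)$, we then have
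\begin{equation}\label{eq:convex}
V+\kappa=(1-\lambda(\kappa))\,V+\frac1A\sum\beta_iv_i .
\end{equation}

\begin{lemma}\label{lem:nearest}
Let $V\in\cE$ and $x=[V,\kappa]$. Then $V$ is a nearest point of $\cE$ to $x$ if and only if $(V,\kappa)$ is admissible. In that case, if $\lambda(\kappa)<1$ the nearest point is unique. If $\lambda(\kappa)=1$, every nearest point $V'$ satisfies $\langle V',v_i\rangle=A$ for all $i$ with $\beta_i>0$.
\end{lemma}

\begin{proof}
If the pair is admissible and $V'\in\cE$, then \eqref{eq:convex} gives $\langle V+\kappa,V'\rangle\ge1=\langle V+\kappa,V\rangle$, because $\langle V,V'\rangle\ge1$ and $\langle v_i,V'\rangle\ge A$. So $V$ is a nearest point, and the case of equality yields the last two claims.

Conversely, let $V$ be a nearest point. The active constraints have independent gradients, so by the Lagrange multiplier rule $\kappa$ is a non-negative combination of the $n_i$. Suppose that $\lambda(\kappa)>1$. The point $x'=[V,\kappa/\lambda(\kappa)]$ is interior to the segment from $V$ to $x$, so $V$ is its only nearest point. By \eqref{eq:convex}, $x'$ lies in the span of the $v_i$, and by genericity $V$ does not. In particular at least two horoballs are active.

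If exactly two are active, a small rotation about the geodesic joining their centres fixes $x'$ and moves $V$ within $\cE$. If three are active, the reflection in the plane through their centres fixes $x'$ and moves $V$ to another point, which lies in $\cE$ by Lemma \ref{lem:four}. Both cases contradict uniqueness.
\end{proof}

Given $x\in\HH$, choose an admissible pair with $x=[V,\kappa]$, write $\kappa=\sum_{k\in I}c_kf_k$ as in Proposition \ref{prop:frames}, and define
\[
\Theta(x)=[o,\sigma],\qquad\sigma=\sum_{k\in I}c_ke_k .
\]

\begin{proposition}\label{prop:theta}
The map $\Theta$ is well defined and continuous. It takes values in $D$, it equals $o$ on $\cE$, and
\begin{equation}\label{eq:height}
H_\cP\le H_\cF\circ\Theta\le\max\{1,H_\cP\}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:lambda} we have $c_1+\sqrt3c_2+3c_3\le\lambda(\kappa)\le1$, where $c_k=0$ for $k\notin I$. So $[o,\sigma]\in D$ by \eqref{eq:D}. For $x\in\cE$ we have $\kappa=0$ and $\Theta(x)=o$.

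Let $V'$ be another nearest point. By Lemma \ref{lem:nearest} there is an isometry which sends $V$ to $V'$ and fixes the vectors $v_i$ with $\beta_i>0$. It fixes $x$. If there are three such vectors, it carries frames at $V$ to frames at $V'$. If there are two, the frame of $\kappa$ lies on the corresponding side and is defined in terms of these two horoballs only, so its image is again a frame. Hence $\sigma$ does not depend on the choice of $V$.

Let $x_N\to x$. Along a subsequence, the active horoballs and the type are constant, and the nearest points, frames and coefficients converge. Active horoballs remain active in the limit, and only finitely many points have three active horoballs. So the limit of the frames is a frame. After discarding the vectors whose coefficient has become zero, we obtain the expression that defines $\Theta(x)$. This proves continuity.

We turn to \eqref{eq:height}. Since $v_{B_\infty}=A(o+e_1)$, we have $\langle o+\sigma,v_{B_\infty}\rangle=A(1-\sigma\cdot e_1)$. For an active horoball, \eqref{eq:gram} gives
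\[
\langle V+\kappa,v_i\rangle=A(1-\kappa\cdot n_i)\ge A(1-\sigma\cdot e_1),
\]
with equality if $1\in I$ and $n_i=f_1$. For any other horoball, \eqref{eq:convex} gives
\[
\langle V+\kappa,v_B\rangle\ge(1-\lambda(\kappa))A+2\lambda(\kappa)/A\ge A\ge A(1-\sigma\cdot e_1).
\]
As $|\kappa|=|\sigma|$, we get $H_\cP(x)\le H_\cF(\Theta(x))$, with equality if $1\in I$. If $1\notin I$, then $\Theta(x)\in D\cap\Pi_1$, where $H_\cF=y\le1$.
\end{proof}

\section{Comparison of Laplacians}\label{s:lap}

We now bring the two previous sections together. The following inequality is the central step of the paper.

\begin{theorem}\label{thm:lap}
Let $\cP$ be generic, let $F\in C_b^\infty$ be monotone, and put $u=F\circ\Theta$. Then $\Delta F(o)\ge0$, the function $u$ is Lipschitz, and in the sense of distributions
\[
\Delta u\le(\Delta F)\circ\Theta-\Delta F(o)\,\one_\cE .
\]
\end{theorem}

\begin{proof}
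For $I\subset\{1,2,3\}$, let $\Sigma_I$ be the totally geodesic subspace through $o$ spanned by the $e_k$ with $k\in I$. It is the intersection of the walls $\Pi_k$ with $k\in I^c=\{1,2,3\}\setminus I$. Hence $\nabla F$ is tangent to $\Sigma_I$. Moreover, along $\Sigma_I$,
\begin{equation}\label{eq:model}
\Delta F=\Delta_{\Sigma_I}F+\sum_{k\in I^c}\nabla^2F(\nu_k,\nu_k).
\end{equation}
This is clear when the normals $\nu_k$, $k\in I^c$, are orthogonal. In the remaining cases the reflections $r_k$, $k\in I^c$, act irreducibly on the normal space. The Hessian is then a multiple of the metric on that space, and \eqref{eq:model} holds again. Taking $I=\emptyset$, we have $\nabla F(o)=0$, and Lemma \ref{lem:mono}(1) with $j=4$ gives $\Delta F(o)\ge0$.

A frame of type $I$ at $V$ determines an isometric embedding $\iota:\Sigma_I\to\HH$ and a linear function $\phi$ on $\Sigma_I$. For $\sigma=\sum_{k\in I}c_ke_k$ they are given by
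\[
\iota[o,\sigma]=\Big[V,\sum_{k\in I}c_kf_k\Big],\qquad
\phi[o,\sigma]=b_4(o)\,\frac{1-\sum_{k\in I}c_k\lambda(f_k)}{\sqrt{1-|\sigma|^2}} .
\]
By \eqref{eq:D}, the function $b_4$ is given by the same formula as $\phi$, with $1,\sqrt3,3$ in place of $\lambda(f_1),\lambda(f_2),\lambda(f_3)$. For $k\le3$, the function $b_k$ is a positive multiple of $c_k/\sqrt{1-|\sigma|^2}$. So, by \eqref{eq:lambda}, $\phi$ is the restriction of a function of the form considered in Lemma \ref{lem:mono}(2).

For an admissible pair with $x=[V,\kappa]$, put
\[
Y(V,\kappa)=d\iota\big(\nabla F(\Theta(x))\big)\in T_x\HH,
\]
where $\iota$ comes from the frame of $\kappa$. This vector is bounded, and it depends continuously on the pair. Indeed, in the limiting argument of Proposition \ref{prop:theta}, discarding vectors of a frame restricts $\iota$ to a smaller subspace $\Sigma_{I'}$, and at the limit point $\nabla F$ is tangent to $\Sigma_{I'}$.

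\smallskip
\emph{Step 1: the smooth pieces.} By Remark \ref{rem:all}, the frames of type $I$, with their base points, form a semialgebraic family of dimension at most $3-|I|$. Apart from a subfamily of dimension less than $3-|I|$, a frame remains a frame under the small motions listed in the table below. Here exactly two horoballs are active for the types $\{1,2\}$ and $\{2\}$, and $\Lambda$ is the geodesic joining their centres. Exactly one is active for the type $\{1\}$.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|p{6.6cm}|l}
$I$ & motion of the frame & factors $J_k$, $k\in I^c$\\ \hline
$\{1,2,3\}$ & none & none\\
$\{1,3\}$ & rotation at $V$ about $f_1$ & $J_2=b_3$\\
$\{2,3\}$ & rotation at $V$ about the pole of the side containing $f_2$ & $J_1=2b_2+b_3$\\
$\{1,2\}$ & rotation about $\Lambda$ & $J_3=\phi$\\
$\{3\}$ & rotations fixing $V$ & $J_1=J_2=b_3$\\
$\{2\}$ & sliding $f_2$ along its side, and rotation about $\Lambda$ & $J_1=b_2$, $J_3=\phi$\\
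$\{1\}$ & translations along the horospheres of the active horoball & $J_2=J_3=b_4$
\end{tabular}
\end{center}

The exceptional frames sweep out a set of dimension at most two. The points with $\lambda(\kappa)=1$ lie in finitely many planes and lines. Let $Z$ be a closed semialgebraic set of dimension at most two which contains these two sets and $\partial\cE$.

In the interior of $\cE$ the function $u$ is constant, and the required inequality is an equality. Let $x\notin Z\cup\cE$ have type $I$. As the frame moves, the leaves $\iota(\Sigma_I)$ foliate a neighbourhood of $x$, and the trajectories of the motion are orthogonal to them. These are cylindrical, polar or horospherical coordinates. For $I=\{2\}$ they are polar coordinates in a half-plane bounded by $\Lambda$, rotated about $\Lambda$. By Lemma \ref{lem:nearest} and Proposition \ref{prop:frames}, $\Theta=\iota^{-1}$ on each leaf near $x$. Therefore $u$ is smooth near $x$, its gradient is $Y$, and
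\begin{equation}\label{eq:piece}
\Delta u(x)=\big(\Delta_{\Sigma_I}F+\nabla\log J\cdot\nabla F\big)(\Theta(x)),
\end{equation}
where $J$ is the transverse volume density along the leaf of $x$, read on $\Sigma_I$.

We claim that $J$ is a constant multiple of $\prod_{k\in I^c}J_k$. A rotation contributes the hyperbolic sine of the distance to its axis. On a half-plane bounded by the axis, this is a linear function vanishing on the axis.
\begin{itemize}
\item For $I=\{1,3\}$ the axis corresponds to $\Pi_2\cap\Pi_3$, which gives $b_3$.
\item For $I=\{2,3\}$ it corresponds to the line of $\Pi_1$ through $o$ orthogonal to $e_2$. This line has direction $\nu_3$, and $(2\nu_2+\nu_3)\cdot\nu_3=0$, which gives $2b_2+b_3$.
\item In the plane through $V$ and $\Lambda$, the geodesic $\Lambda$ has equation $\lambda(\kappa)=1$. So rotation about $\Lambda$ gives $\phi$.
\item For $I=\{2\}$ and $I=\{3\}$, the hyperbolic sine of the distance to $o$ is proportional on $D\cap\Sigma_I$ to $b_2$ and $b_3$ respectively.
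\item For $I=\{1\}$ the density is $y^{-2}$, and $b_4$ is proportional to $1/y$ on the vertical line $\Sigma_I$.
\end{itemize}
This proves the claim.

All the factors are positive at $\Theta(x)$. A factor $J_k$ other than $\phi$ is a non-negative combination of the $b_j$ with $j>k$. So Lemma \ref{lem:mono}(1) gives
\[
\nabla\log J_k\cdot\nabla F\le\nabla^2F(\nu_k,\nu_k).
\]
The same holds for $J_3=\phi$. Indeed $0<\phi\le b_4$, and $\nabla\log\phi\cdot\nabla F\le\nabla\log b_4\cdot\nabla F$ by Lemma \ref{lem:mono}(2). Comparing \eqref{eq:piece} with \eqref{eq:model}, we obtain $\Delta u(x)\le\Delta F(\Theta(x))$.

\smallskip
\emph{Step 2: the interfaces.} Where $\lambda(\kappa)<1$ the admissible pair is unique and depends continuously on $x$. So $\nabla u=Y$ extends continuously across $Z$ there.

Outside finitely many lines, a point with $\lambda(\kappa)=1$ has $\kappa=\sum\beta_in_i$ with $\beta_1,\beta_2,\beta_3>0$. It lies inside the ideal triangle spanned by the centres of the three active horoballs. By Lemma \ref{lem:nearest}, nearby points on one side of this triangle have nearest point $V$, and those on the other side have as nearest point the mirror image of $V$. On the side of $V$ the gradient of $u$ extends continuously, with value $Y(V,\kappa)$. The linear function $(1-\lambda(\kappa))/\sqrt{1-|\kappa|^2}$ vanishes on the triangle and is positive at $V$. Hence the normal derivative of $u$ towards $V$ has the sign of $\nabla\phi\cdot\nabla F$ at $\Theta(x)$, where $\phi=0$. By Lemma \ref{lem:mono}(2) this derivative is non-positive, provided that $b_4(\Theta(x))>0$.

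To check the last condition, note that $\kappa$ does not point to a side, so $3\in I$. Then
\[
c_1+\sqrt3c_2+3c_3=3\,\kappa\cdot f_3=3\sum\beta_i\,n_i\cdot f_3\le1 .
\]
Equality would give $f_3\cdot(n_1+n_2+n_3)=1$, whereas $|n_1+n_2+n_3|<1$ by \eqref{eq:obtuse}. So $b_4(\Theta(x))>0$. The same argument applies on the other side of the triangle, and Lemma \ref{lem:glue} completes the proof.
\end{proof}

\section{Extremality of the Ford packing}\label{s:main}

In this section we prove the theorems stated in the introduction. We will use the following consequence of \eqref{eq:height} and Lemma \ref{lem:mono}(3). If $\Theta_N$ is the folding map of a packing $\cP_N$ from Lemma \ref{lem:approx}, and $x^*$ is defined by $\cP$, then
\begin{equation}\label{eq:star}
F(\Theta_N(x))\le F(x^*)\qquad\text{for every monotone }F .
\end{equation}

\subsection{Brownian motion}

\begin{proof}[Proof of Theorem \ref{thm:heat}]
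Let $\chi:[0,\infty)\to[0,1]$ be smooth, non-decreasing and constant near infinity. For $p>2$ put $G_p=\chi\big(E_\cF(\cdot,p)^{1/p}\big)$. This function is monotone by Corollary \ref{cor:mono}. It is constant on $D$ outside a compact set, so it belongs to $C_b^\infty$. Moreover $G_p\ge\chi\circ H_\cF$, and $G_p\to\chi\circ H_\cF$ pointwise as $p\to\infty$.

Put $u_t=(P_tG_p)\circ\Theta_N$. By Proposition \ref{prop:preserve} and Theorem \ref{thm:lap}, we have $\Delta u_t\le\partial_tu_t$ in distributions for each $t$. By \eqref{eq:test}, the function $t'\mapsto P_{t-t'}u_{t'}(x)$ is non-decreasing on $[0,t]$. Using \eqref{eq:height} and \eqref{eq:star}, we obtain
\[
P_t(\chi\circ H_{\cP_N})(x)\le P_tu_0(x)\le u_t(x)\le P_tG_p(x^*).
\]
Let $N\to\infty$ and $p\to\infty$. Then let $\chi$ increase to the indicator function of $(\theta,\infty)$.
\end{proof}

\subsection{Eisenstein series}
We prove the inequality with a remainder term, which will settle the cases of equality.

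\begin{proposition}\label{prop:remainder}
For every horoball packing $\cP$, every $x\in\HH$ and every $s>2$,
\[
E_\cP(x,s)+\mu\,E_\cF(o,s)\,R_\mu\one_{\cE(\cP)}(x)\le E_\cF(x^*,s).
\]
\end{proposition}

\begin{proof}
Choose $L>\max\{1,H_\cP(x)\}$ and let $F=R_\mu(\chi_L\circ H_\cF)$. This function is monotone by Corollary \ref{cor:mono}, and $\Delta F=\mu F-\chi_L\circ H_\cF$. In particular $\Delta F(o)=\mu F(o)$. Since $\cE(\cP)\subset\cE(\cP_N)$, Theorem \ref{thm:lap} and \eqref{eq:height} give
\[
(\mu-\Delta)(F\circ\Theta_N)\ge\chi_L\circ H_{\cP_N}+\mu F(o)\one_{\cE(\cP)} .
\]
By \eqref{eq:res} and \eqref{eq:star},
\[
R_\mu(\chi_L\circ H_{\cP_N})(x)+\mu F(o)R_\mu\one_{\cE(\cP)}(x)\le F(x^*).
\]
Now apply \eqref{eq:eisres} to $\cP_N$ and to $\cF$, divide by $c$, and let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eis}]
The inequality is contained in Proposition \ref{prop:remainder}. The kernel of $R_\mu$ is positive, so equality forces $\cE(\cP)$ to have zero volume, and Lemma \ref{lem:rigid} applies.

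If $H_\cP(x)\le1$, then $x^*=(0,1)$. By \eqref{eq:hB}, the horoball of $\cF$ centred at the reduced fraction $a/c\in K\cup\{\infty\}$ has $h_B(0,1)=(|a|^2+|c|^2)^{-1}$. The ring $\cO$ is principal and has six units, so
\[
6\,\zeta_K(s)\,E_\cF((0,1),s)=\sum_{(a,c)\in\cO^2\setminus\{0\}}(|a|^2+|c|^2)^{-s}.
\]
By a formula of Liouville (see \cite{wi}), the number of solutions of $|a|^2+|c|^2=n$ is $12$ times the sum of the divisors of $n$ that are prime to $3$. Hence the right-hand side equals $12(1-3^{1-s})\zeta(s)\zeta(s-1)$.
\end{proof}

\subsection{Balls resting on a plane}

\begin{proof}[Proof of Theorem \ref{thm:ford}]
The family $\cP=\cB\cup\{B_\infty\}$ is a horoball packing, and $(z,y)^*=(0,y)$ for $y\ge1$. Let $m_\cB$ be the measure on $\CC$ with an atom of mass $d_B^s$ at each $z_B$, and let $m_*$ be the corresponding measure for the Eisenstein Ford spheres. Consider the probability density
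\[
k_y(z)=\frac{s-1}{\pi}\,\frac{y^{2s-2}}{(|z|^2+y^2)^s}.
\]
By \eqref{eq:hB}, we have $E_\cP((z,y),s)=y^s+\frac{\pi}{s-1}y^{2-s}(k_y*m_\cB)(z)$. So Proposition \ref{prop:remainder} reads
\begin{equation}\label{eq:conv}
(k_y*m_\cB)(z)+C_s\,y^{s-2}R_\mu\one_{\cE(\cP)}(z,y)\le(k_y*m_*)(0)
\end{equation}
for $y\ge1$, with a constant $C_s>0$. The measure $m_*$ is periodic with mean density $\delta_s^*$, and the Euclidean gradient of $\log k_y$ is at most $s/y$. Hence the right-hand side tends to $\delta_s^*$ as $y\to\infty$.

Drop the second term of \eqref{eq:conv} and integrate over $|z|\le R+R'$. This gives
\[
m_\cB(\{|z|\le R\})\int_{|z|\le R'}k_y\ \le\ \pi(R+R')^2\,(k_y*m_*)(0).
\]
Letting $R$, then $R'$, and then $y$ tend to infinity, we obtain $\delta_s(\cB)\le\delta_s^*$.

Suppose now that $\cB$ is periodic, and average \eqref{eq:conv} over a period. The first term has mean $\delta_s(\cB)$. The mean of $R_\mu\one_{\cE(\cP)}$ is a bounded function of $y$ which solves $\Delta u=\mu u$ for $y>1$. It therefore equals $c'y^{2-s}$ there, and $c'>0$ unless $\cE(\cP)$ has zero volume. Letting $y\to\infty$, we get $\delta_s(\cB)+C_sc'\le\delta_s^*$. In the case of equality, Lemma \ref{lem:rigid} provides an isometry taking $\cP$ to $\cF$. As $\Gamma$ is transitive on $\cF$, we may assume that it preserves $B_\infty$, and then it is a Euclidean congruence. The converse is \eqref{eq:const}.
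\end{proof}

For manifolds, Theorem \ref{thm:ford} bounds the lengths of the geodesics between cusps. Equivalently, it bounds the coefficient of $y^{2-s}$ in the constant term of the Eisenstein series.

\begin{corollary}\label{cor:manifold}
Let $M$ be a complete orientable hyperbolic $3$-manifold, with a family of embedded horospherical cusp neighbourhoods having disjoint interiors. Let $T$ be a torus bounding one of them. Then for every $s>2$,
\[
\sum_{\alpha}e^{-s\,\ell(\alpha)}\le\frac{2\operatorname{area}(T)}{\sqrt3}\,\frac{\zeta_K(s-1)}{\zeta_K(s)}.
\]
The sum is over the oriented geodesic arcs $\alpha$, of length $\ell(\alpha)\ge0$, which leave $T$ orthogonally and end by entering one of the neighbourhoods orthogonally. Equality holds if and only if the neighbourhoods lift to a copy of $\cF$.
\end{corollary}

\begin{proof}
Lift $T$ to $\partial B_\infty$. The other lifted horoballs form a periodic packing over the plane, with period cell of area $\operatorname{area}(T)$. Modulo the period lattice they correspond to the arcs $\alpha$, and $d_B=e^{-\ell(\alpha)}$.
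\end{proof}

\subsection{Examples}

\begin{example}[The limiting cases]\label{ex:limits}
A packing of discs of diameter one gives a packing over the plane whose $s$-density, for every $s$, is the upper density of the centres. Since $\delta_s^*\to2/\sqrt3$ as $s\to\infty$, Theorem \ref{thm:ford} implies Thue's theorem.

On a hyperbolic manifold or orbifold of finite volume, the law of $W_t$ converges to the normalised volume. So Theorem \ref{thm:heat}, with $\theta=1$ and $t\to\infty$, shows that disjoint cusp neighbourhoods occupy at most the proportion
\[
\frac{\operatorname{vol}(D\cap B_\infty)}{\operatorname{vol}(D)}=0.8532\ldots
\]
of the volume. This is the bound of \cite{bo,me}. Neither result was used in our proofs.
\end{example}

\begin{example}[Volume]
Take $s=3$. A hexagonal layer of balls of diameter one fills $0.604\ldots$ of the slab, and the Ford spheres of the Gaussian integers fill $0.677\ldots$ of it. The maximum is $0.731\ldots$. At this exponent the second bound of Theorem \ref{thm:eis} equals $6\sqrt3/\pi$.
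\end{example}

\begin{example}[No comparison term by term]
The Eisenstein Ford spheres have no diameter strictly between $1/3$ and $1$. A hexagonal layer of balls of diameter $1/2$ therefore has four times as many balls of diameter at least $1/2$ per unit area. Thus the Ford spheres do not maximise the number of balls above a given size, although they maximise every convergent power sum.
\end{example}

\begin{remark}
Some hypothesis such as periodicity is needed for uniqueness in Theorem \ref{thm:ford}, because removing one ball does not change $\delta_s$. The pointwise inequality of Theorem \ref{thm:eis} detects every such change.
\end{remark}

\end{document}
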